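\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\def\Fb{\breve F}
\def\Ob{\breve{\mathcal O}}
\def\O{\mathcal O}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\L{\mathcal L}
\def\BT{\mathcal B}
\def\HH{\mathcal H}
\def\TT{\mathcal T}
\def\CC{\mathcal C}
\def\KK{\mathbb K}
\def\V{\mathsf V}
\def\disc{\overline{\mathbb B}}
\def\Ad{\operatorname{Ad}}
\def\Spa{\operatorname{Spa}}
\def\AS{\mathrm{AS}}
\def\GL{\mathrm{GL}}

\begin{document}

\title{Comparison of the cohomology of dual towers in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fargues proved that the Lubin--Tate and Drinfeld towers have the same compactly supported cohomology in the limit over all levels. We show that this isomorphism matches the Moy--Prasad levels of the two towers exactly. The result holds for every pair of dual towers of local shtukas: the reductive group may be wildly ramified, the residue characteristic $p$ is arbitrary, and the coefficients are any $\Z_\ell$-algebra with $\ell\ne p$. We also treat non-basic towers, and the coefficient sheaves of the geometric Jacquet--Langlands correspondence. The proof cuts the Fargues--Fontaine curve along circles and glues it back.
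\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$. Let $G$ be a connected reductive group over $F$, $b\in G(\Fb)$, and $\mu$ a conjugacy class of cocharacters. Write $J$ for the $\sigma$-centralizer of $b$ and $(\M_K)_{K\subset G(F)}$ for the associated tower of moduli of local shtukas, over a completed algebraic closure $C$ of $F$. For $\ell\neq p$ and a $\Z_\ell$-algebra $\Lambda$, the compactly supported cohomology
$$\mathbf H^i=\varinjlim_K H^i_c(\M_K,\mathcal S_\Lambda)$$
is a smooth representation of $G(F)\times J(F)$. Here $\mathcal S_\Lambda$ is a Satake sheaf; for a local Shimura variety one takes the constant sheaf, up to shift. Our main results are the following.

\begin{itemize}
\item The two groups define the same depth filtration. For all $i$ and all real $r\geq0$,
$$\sum_{x\in\BT(G)}(\mathbf H^i)^{G_{x,r+}}\;=\;\sum_{y\in\BT(J)}(\mathbf H^i)^{J_{y,r+}},$$
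where $x$ and $y$ run over the Bruhat--Tits buildings. There is no hypothesis on $G$, $p$, $b$ or $\mu$ (Theorem \ref{main}).
\item When $b$ is basic, the isomorphism with the cohomology of the dual tower $(\check\M_{K'})_{K'\subset J(F)}$ therefore restricts, for each $r$, to an isomorphism
$$\sum_x H^i_c(\M_{G_{x,r+}},\mathcal S_\Lambda)\;\simeq\;\sum_y H^i_c(\check\M_{J_{y,r+}},\mathcal S_\Lambda)$$
(Corollary \ref{dual}). The known comparison theorem is the union of these over $r$.
\item For the Lubin--Tate and Drinfeld towers, the same holds with coefficients in a $D^\times$-equivariant sheaf $\F$ on $\mathbb P^{n-1}$ and its transfer $\mathrm{JL}(\F)$ to Drinfeld's space, as soon as $r\ge d(\F)$. The threshold $d(\F)$ is finite for constructible sheaves and cannot be lowered in general (Theorem \ref{LT}).
\end{itemize}

For wildly ramified tori the Moy--Prasad filtration involves a convention. We use the minimal congruent filtration of Yu \cite{Yu}, as in \cite{KP}. It gives the original groups of \cite{MP1,MP2} when $G$ is tamely ramified, simply connected or adjoint.

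\subsection*{The comparison theorem and depth}

Building on Faltings \cite{Fal}, Fargues \cite{Far} constructed an equivalence $\mathrm{JL}$ between smooth equivariant \'etale sheaves on $\mathbb P^{n-1}$ and on $\Omega$, and an isomorphism between the cohomology complexes of the two towers. The duality of towers is now known for all basic data \cite[\S23.3]{SW}, \cite{FS}. The comparison has also been carried over to de Rham and Hyodo--Kato cohomology \cite{DRC,DN}. These are statements about the limit. They show that a class of finite level on one side has some finite level on the other, without saying which.

In some cases the level can be found by computing the representations that occur. For the Lubin--Tate tower with $\overline{\mathbb Q}_\ell$-coefficients one can combine the description of the cohomology (see \cite{Dat}) with the preservation of depth by the Jacquet--Langlands correspondence (see \cite{ABPS}). More generally, Hecke operators preserve the parameters of Fargues and Scholze \cite{FS}, so one may try to read the depth on the parameter. Cotner and Feng \cite{CF} show that this can be done for Yu's supercuspidal representations, which covers tame groups when $p$ is not too small. See also \cite{Fu} for depth zero and \cite{CDT} for the parameters expected of Moy--Prasad types. In general, however, the depth of a parameter is not the depth of the representation. This happens for $\mathrm{SL}_2(\mathbb Q_2)$ \cite{ABPS} and for wild restrictions of scalars \cite{AP}. Our proof uses neither parameters nor any classification of representations.

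\subsection*{Regluing}

The model for the argument is the disjointness theorem of Deligne and Lusztig \cite[\S6]{DL}, where two characters of finite groups are compared by means of a connected group. The group-theoretic input is a form of the argument by which Moy and Prasad show that minimal $K$-types in one representation have the same depth. A harmonic-analytic counterpart of our result is the stability of the depth projector, studied in \cite{BKV}.

A point of the tower is an isomorphism $g$ between two $G$-bundles on the Fargues--Fontaine curve, away from one point. Cut the curve along a circle. Glue the first bundle back by an element $h_1$ of a Moy--Prasad group with coefficients in the functions on the circle, and the second by $h_2=gh_1g^{-1}$. If $h_2$ also lies in a Moy--Prasad group, the bundles keep their isomorphism classes and their level structures, and $g$ becomes a new point of the tower. A character $\chi$ of the first level subgroup gives a local system on the group of pairs $(h_1,h_2)$. Suppose that $\chi$ is non-degenerate and deeper than the second level. Then this group contains a disc on which the local system is an Artin--Schreier sheaf, and the $\chi$-isotypic cohomology vanishes.

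\subsection*{Description of the different parts}

Section 1 extends Moy--Prasad groups to points in Banach algebras. Section 2 proves a Lang theorem for these groups on the curve. Section 3 constructs the discs and proves the vanishing theorem. There the radius of the circle is chosen generically with respect to the given point of the tower. The functions on the circle then form a field, over which even wild groups keep their structure. Sections 4 and 5 contain the main results. We do not treat modifications between two non-basic bundles.

\subsection*{Notation}

Let $\pi$ be a uniformizer of $F$ and $\mathbb F_q$ its residue field. Let $\Fb$ be the completed maximal unramified extension, with ring of integers $\Ob$ and Frobenius $\sigma$. Norms are written additively, with $v(\pi)=1$. Banach $\Fb$-algebras $B$ are commutative, with a submultiplicative norm, and $B^\circ=\{v\ge0\}$. Tensor products carry the tensor norm.

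\section{Moy--Prasad groups with values in a Banach algebra}

\subsection{Reminders}\label{rem}

Let $J$ be a connected reductive $F$-group. The group $M=J_{\Fb}$ is quasi-split. Write $\sigma_J$ for its Frobenius, $\BT(M)$ for its reduced building, and $\BT(J)=\BT(M)^{\sigma_J}$. Let $T$ be the centralizer of a maximal split torus of $M$, with relative roots $\Phi$ and root groups $U_a$. Every point of $\BT(J)$ lies in the apartment of such a $T$ that is stable under $\sigma_J$.

For $x$ in the apartment of $T$ and $r>0$, the group $M_{x,r}\subset M(\Fb)$ is generated by the $U_{a,x,r}$ and by the term $T_r$ of the minimal congruent filtration. For $x\in\BT(J)$ put $J_{x,r}=(M_{x,r})^{\sigma_J}$. We use the following standard facts \cite{Yu}, \cite[Chapters 7, 8, 13 and \S B.10]{KP}.
\begin{enumerate}
\item[(F1)] $T_r$ is functorial in $T$, and is the usual unit filtration if $T$ is induced.
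\item[(F2)] $M_{x,r}$ is the product of $T_r$ and the groups $U_a(\Fb)\cap M_{x,r}$, for $a$ non-divisible. All these groups are the $\Ob$-points of smooth affine models with connected unipotent special fibre. We write $\TT_r$ and $\mathcal U_{a,x,r}$ for the models of the factors.
\item[(F3)] $[M_{x,r},M_{x,r'}]\subset M_{x,r+r'}$ for $r'\ge 0$. The quotient $\V=M_{x,r}/M_{x,r+}$ is killed by $p$. It is the direct sum of the images $\V_0$ of $T_r$ and $\V_a$ of $U_{a,x,r}$, $a\in\Phi$.
\item[(F4)] For $(z,r')$ close to $(x,r)$ one has $M_{x,r+}\subset M_{z,r'+}\subset M_{x,r}$. The first inclusion also holds for $r=0$.
\end{enumerate}
By (F2) these groups are connected perfect pro-unipotent groups over $\overline{\mathbb F}_q$. By (F3), $\V$ and its connected subgroups are products of copies of the perfect additive group.

\subsection{Non-degenerate characters}

For a smooth representation $V$ of $J(F)$ over a $\Z[1/p]$-algebra, put $V_{\le r}=\sum_{x\in\BT(J)}V^{J_{x,r+}}$. Invariants under a pro-$p$ group are exact, so $(V/V_{\le r})_{\le r}=0$.

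\begin{defi}
Let $r>0$. A character $\chi:J_{x,r}/J_{x,r+}\to\mu_p$ is \emph{non-degenerate of depth $r$} if its kernel in $J_{x,r}$ contains no $J_{z,r'+}$ with $z\in\BT(J)$ and $0\le r'<r$.
\end{defi}

\begin{lemm}\label{exist}
Let $V\ne0$ be a smooth representation over a $\Z[1/p,\mu_p]$-algebra. There is a least $r\geq 0$ with $V_{\le r}\ne0$. If $r>0$, then $V$ contains a non-degenerate character of depth $r$.
\end{lemm}

\begin{proof}
It suffices to let $x$ vary in a closed chamber. By compactness and (F4), the infimum $r$ is attained at some $x$. If $r>0$, then $V^{J_{x,r+}}$ is a sum of eigenspaces for $J_{x,r}$. Every character that occurs is non-degenerate, because $r$ is minimal.
\end{proof}

For irreducible $V$, this $r$ is the depth of $V$. A character $\chi$ of $J_{x,r}/J_{x,r+}=\V(\mathbb F_q)$ defines, through the Lang isogeny, a multiplicative local system $\L_\chi$ on $\V$. For a positive system $\Phi^+$, put $\V^+=\V_0\oplus\bigoplus_{a\in\Phi^+}\V_a$.

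\begin{lemm}\label{nondeg}
If $\chi$ is non-degenerate, then $\L_\chi$ is non-trivial on $\Ad(k)\V^+$ for every $k\in M_{x,0}$ and every $\Phi^+$.
\end{lemm}

\begin{proof}
Fix a small closed ball around $x$ in $\BT(M)$, and let $r'<r$ be close to $r$. If $z$ is in the ball, every apartment containing $z$ contains $x$. In the decomposition of $\V$ given by such an apartment, the image of $M_{z,r'+}$ is
$$\V(z)=\V_0\oplus\bigoplus_{a(z-x)>r'-r}\V_a .$$
Let $\Theta$ be the set of $z$ in the ball such that $\L_\chi$ is trivial on $\V(z)$. It is stable under $\sigma_J$, and closed by (F4). It is convex: two points lie in one apartment, and triviality on a direct sum is tested on the summands.

Suppose that $\L_\chi$ is trivial on $\Ad(k)\V^+$. Take $z$ near $x$ with $z-x$ regular dominant, and then $r'$ close enough to $r$. Then $kz\in\Theta$. By the Bruhat--Tits fixed point theorem, $\Theta$ contains a point $z'\in\BT(J)$. The group $\V(z')$ is connected and defined over $\mathbb F_q$, so $\chi$ is trivial on its rational points. Hence $\chi$ is trivial on $J_{z',r'+}$, a contradiction.
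\end{proof}

\subsection{Charts}\label{charts}

Let $H$ be the simply connected cover of the derived group of $M$, and $\bar H$ the adjoint group. Fix a finite Galois extension of $\Fb$ splitting all the groups under consideration, of degree $d_0$.

Call a complete real-valued extension $E/\Fb$ \emph{transverse} if $v(E^\times)\cap\frac1{d_0}\Z=\Z$. Examples are the fields $F_m=\Fb(\pi^{1/m})$ with $m$ prime to $pd_0$. Let $F'/\Fb$ be a subextension of the splitting field. Then $F'\otimes_{\Fb}E$ is a field whose valuation is the tensor norm, since the first $[F':\Fb]$ powers of a uniformizer have distinct valuations modulo $v(E^\times)$. So $M_E$ has the same relative roots and the same apartment as $M$. Its root datum carries a valuation given by the same formulas \cite[\S4.2]{BT2}.

We put coordinates on the big cell $\prod_{a<0}U_a\times T_H\times\prod_{a>0}U_a$ of $H$, where $a$ is non-divisible, and a norm on each coordinate. A Chevalley--Steinberg system fixes an origin of the apartment.
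\begin{itemize}
\item The torus is induced: $T_H=\prod_i\operatorname{Res}_{F'_i/\Fb}\mathbb G_m$. We use the coordinates $t_i-1$, with norm $v$.
\item If $2a\notin\Phi$, then $U_a=\operatorname{Res}_{F_a/\Fb}\mathbb G_a$. We use its coordinate $u$, with norm $v(u)+a(x)$.
\item If $2a\in\Phi$, then $U_a=\{(u,u'):u'+\bar u'=u\bar u\}$ for a quadratic extension $F_a/F_{2a}$. Choose $\lambda\in F_a$ of maximal valuation among the elements of trace $1$. We use $u$ and the trace-zero element $u''=u'-\lambda u\bar u$, with norms $v(u)+\frac12v(\lambda)+a(x)$ and $v(u'')+2a(x)$.
\end{itemize}
This defines an open immersion, which we denote by $\log$, of the big cell into a normed $\Fb$-vector space $(\mathfrak h,v_x)$. The same construction applies to $\bar H$.

In the third case, the choice of $\lambda$ makes $F_{2a}\lambda$ orthogonal to the trace-zero line. Hence $v(u')=\min(v(\lambda)+2v(u),v(u''))$ over every transverse field. The group law of $U_a$ is addition, plus a bilinear term in the coordinates $u$ which does not increase norms. In all three cases $T$ acts linearly on the coordinates.

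The definitions and (F2) now give
\begin{equation}\label{test}
H(F_m)_{x,r}=\{v_x\circ\log\ge r\}\quad(r>0),\qquad U_a(E)_{x,0}=\{u\in U_a(E):v_x(\log u)\ge0\}
\end{equation}
for $E$ transverse, and likewise for $\bar H$. Let $\HH_x$ be the parahoric model of $H$, $\mathsf H_x$ its reductive quotient, and $\HH_{x,r}$ the model of $H_{x,r}$. By construction \cite[\S\S4.3--4.6]{BT2}, $\log$ identifies the big cell of $\HH_x$ with an open subscheme of the lattice $\mathfrak h_{\ge0}$. It identifies the big cell of $\mathsf H_x$ with an open subscheme of $\mathfrak h_{\ge0}/\mathfrak h_{>0}$.

\subsection{Points in a Banach algebra}

For a Banach $\Fb$-algebra $B$ and $r>0$, let $H(B)_{x,r}$ be the set of $B$-points $h$ of the big cell with $v_x(\log h)\ge r$. Let $H(B)_{x,0+}$ be the union of these sets. We use the same notation for $\bar H$.

The torus $T$ may have no good chart, so we keep it as a separate factor. The group $\tilde M=H\rtimes T$ is a central extension of $M$, and $\bar H$ acts on it by conjugation. Put
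$$\tilde M(B)_{x,r}=H(B)_{x,r}\rtimes\TT_r(B^\circ).$$

\begin{lemm}\label{banach}
Let $r,r'>0$.
\begin{enumerate}
\item $H(B)_{x,r}$ and $\bar H(B)_{x,r}$ are groups, and the first maps to the second. For $h\in H(B)_{x,r}$ and $h'\in H(B)_{x,r'}$ one has $v_x(\log hh'-\log h-\log h')\ge r+r'$.
\item The commutator map $\bar H\times\bar H\to H$ sends $\bar H(B)_{x,r}\times\bar H(B)_{x,r'}$ into $H(B)_{x,r+r'}$.
\item $\HH_{x,r}(B^\circ)\subset H(B)_{x,r}$, and $\TT_r(B^\circ)$ maps into $\bar H(B)_{x,r}$.
\item $\tilde M(B)_{x,r}$ is a group. Both it and $H(B)_{x,r}$ are normalized by $\bar H(B)_{x,0+}$ and by $\HH_x(B^\circ)$.
\item Suppose that $\sigma_J$ fixes $T$ and $x$, and let $\varphi:B\to B'$ be a $\sigma$-semilinear isometric isomorphism. The induced map $\varphi_J$ sends $H(B)_{x,r}$ onto $H(B')_{x,r}$. In a suitable orthogonal basis of $\mathfrak h$, it is given modulo $\{v_x\ge2r\}$ by applying $\varphi$ to each coordinate.
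\end{enumerate}
\end{lemm}

\begin{proof}
We first show how to deduce such estimates from the fields $F_m$. Let $\mathcal X$ be a smooth affine $\Ob$-scheme, $H'$ a product of copies of $H$ and $\bar H$, and $H''\in\{H,\bar H\}$. Let $\theta:\mathcal X_{\Fb}\times H'\to H''$ be a morphism of varieties. Suppose that for every $m$ it sends the \emph{test points} $\mathcal X(\Ob)\times H'(F_m)_{x,0+}$ into $H''(F_m)_{x,0+}$.

The open polydisc $\{v_x>0\}$ of $H'$ is an increasing union of closed polydiscs $\Delta$ with radii in some $|F_m^\times|$. The residue field is algebraically closed, so an analytic function on $\widehat{\mathcal X}_\eta\times\Delta$ attains its supremum norm at a test point. The big cell of $H''$ is the non-vanishing locus of a regular function $f$ which on that cell is a character of the torus component. We have $v(f\circ\theta-1)>0$ at the test points, hence everywhere. So $\log\circ\,\theta$ is analytic.

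Write $\log\circ\,\theta=\sum_{\mathbf d}\theta_{\mathbf d}$, where $\theta_{\mathbf d}$ is homogeneous of degree $d_j$ in the coordinates $X_j$ of the $j$-th factor of $H'$. As $\Delta$ grows, Cauchy's inequalities bound each monomial by $1$ on the closed unit polydisc. Therefore
$$v_x\bigl(\theta_{\mathbf d}(z,X)\bigr)\ge\sum_jd_j\,v_x(X_j)$$
for $z\in\mathcal X(B^\circ)$ and $X$ with coefficients in $B$. If $H'=1$ and $\theta(\mathcal X(\Ob))\subset H''_{x,r}$, the same argument gives $\theta(\mathcal X(B^\circ))\subset H''(B)_{x,r}$.

For (1), apply this to multiplication, inversion and $H\to\bar H$, using \eqref{test}. For (2), apply it to the commutator map, which is trivial on both axes. Its hypothesis holds because $\bar H(F_m)_{x,0+}$ is a quotient of $H(F_m)_{x,0+}\rtimes T_{\bar H}(F_m)_{0+}$, and commutators can be computed there. Part (3) is the case $H'=1$, with (F1).

In (4), the assertions that do not involve $\HH_x$ follow from (2) and (3). For $\HH_x$, apply the estimate to the conjugation action on $H$. Then apply it to the commutator map on $\HH_x\times\TT_r$, whose values on $\Ob$-points lie in $H_{x,r}$, as one checks on root groups.

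For (5), apply the estimate to the linearization of $\sigma_J$ and to its inverse. The linear term of $\sigma_J$ is a semilinear isometry of $\mathfrak h$. By Lang's theorem for the stabilizer of a lattice chain, it fixes an orthogonal basis.
\end{proof}

\section{Regluing along circles}

\subsection{Annuli and circles}

Choose $\varpi\in C^\flat$ with $\varpi^\sharp=\pi$, and put $\xi=\pi-[\varpi]$. Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $C^\flat$. Give $R$ its spectral norm, with $v(\varpi)=1$. Write $W$ for $\O_F$-Witt vectors. For $\rho>0$, the ring $W(R^\circ)[1/\pi[\varpi]]$ has the norm
$$v_\rho\Bigl(\sum_j[c_j]\pi^j\Bigr)=\min_j\bigl(j+\rho\,v(c_j)\bigr).$$
For $I=[\rho,\rho']$ let $B_I=B_I(R)$ be its completion for $\min(v_\rho,v_{\rho'})$, and put $B_\rho=B_{[\rho,\rho]}$. These rings do not depend on $R^+$. We recall from \cite[\S\S5.1--5.2]{KL} and \cite[Chapter II]{FS}:
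\begin{itemize}
\item Frobenius is an isometry $\varphi:B_I\to B_{I/q}$.
\item If $I\cap I'=\{\rho\}$, then $B_{I\cup I'}=B_I\times_{B_\rho}B_{I'}$.
\item $\varprojlim_IB_I=\O(Y_S)$, where $Y_S/\varphi^\Z$ is the relative curve, and $\O(Y_S)^{\varphi=1}=\underline F(S)$.
\item $\xi$ is a unit in $B_I$ if $1\notin I$. If $1$ is interior to $I$, then $B_I/\xi=R^\sharp$ and the $\xi$-adic completion of $B_I$ is $B^+_{\mathrm{dR}}(R^\sharp)$.
\end{itemize}
A functor of $S$ will be denoted by the same letter as its associated v-sheaf. Put $R_t=R\langle t^{1/p^\infty}\rangle$.

Suppose that $S$ is strictly totally disconnected. For $s\in\pi_0(S)$, let $C_s$ be the algebraically closed field of that component. Let $U=\Spa(R_U,R_U^+)$ run over the open and closed neighbourhoods of $s$. We refer to replacing $S$ by such a $U$ as \emph{shrinking}. The ring $\varinjlim R_U^\circ/R_U^{\circ\circ}$ is a valuation ring of the residue field of $C_s$ \cite[\S7]{Sch}.

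\begin{lemm}\label{spread}
\begin{enumerate}
\item For $f$ in $B_\rho(R)$ or $B_\rho(R_t)$, with specialization $f_s$, one has $v(f_s)=\sup_Uv(f|_U)$. In particular, for a point $h$ of $H$ or $\bar H$ over one of these rings and $r\geq0$, the condition $v_x(\log h)>r$ spreads from $s$ to some $U$.
\item If $X$ is a smooth affine $\Fb$-variety, every point of $X(B_\rho(C_s))$ lifts to some $X(B_\rho(R_U))$.
\end{enumerate}
\end{lemm}

\begin{proof}
The formula in (1) holds in $R$, hence in $R_t$, hence for finite sums $\sum[c_j]\pi^j$. These sums are dense. For the second assertion, apply the formula first to $f(h)-1$, where $f$ is the equation of the big cell, and then to $\log h$.

The map $B_\rho(R)\to B_\rho(C_s)$ has dense image. By (1) and multiplication by an idempotent, an element of the image has a preimage of almost the same norm. So the map is surjective. The kernel of $\varinjlim B_\rho(R_U)\to B_\rho(C_s)$ consists of elements that become arbitrarily small on shrinking. It is therefore a henselian ideal, and (2) follows.
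\end{proof}

\subsection{Generic circles}

\begin{lemm}\label{generic}
Let $C'/C^\flat$ be complete and algebraically closed, with residue field $\kappa$.
\begin{enumerate}
\item For every $\rho$, the kernel of $\HH_x(W(\O_{C'}))\to\mathsf H_x(\kappa)$ lies in $H(B_\rho(C'))_{x,0+}$.
\item Suppose that $v(C'^\times)$ is countable. For all $\rho$ outside a countable set, $L=B_\rho(C')$ is a transverse valued field, and the group $H(L)_x$ generated by the $U_a(L)_{x,0}$ is contained in $H(L)_{x,0+}\cdot\HH_x(W(\O_{C'}))$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The ring $W(\O_{C'})$ is local, so an element of the kernel lies in the big cell of $\HH_x$. Its logarithm lies in $\mathfrak h_{\ge0}\otimes W(\O_{C'})$ and vanishes in $(\mathfrak h_{\ge0}/\mathfrak h_{>0})\otimes\kappa$. Since $v_\rho>0$ on the maximal ideal of $W(\O_{C'})$, the logarithm has $v_x>0$.

(2) Let $Q\subset\mathbb R$ be the $\mathbb Q$-span of $1$ and the values of $v_x$ on $\mathfrak h\smallsetminus\{0\}$. Choose $\rho$ with $\rho\,v(C'^\times)\cap Q=0$. Every non-zero series $\sum[c_j]\pi^j$ then has a unique dominant term. So $L$ is a valued field with value group $\Z\oplus\rho\,v(C'^\times)$, and it is transverse.

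If an element of $L$ has valuation in $Q$, the coefficient $c_j$ of its dominant term is a unit. Apply this to the coordinates of $u\in U_a(L)_{x,0}$ in an orthogonal basis. We find $u_0\in U_a(L)\cap\HH_x(W(\O_{C'}))$ with $v_x(\log u-\log u_0)>0$. By the form of the group law of $U_a$, we have $uu_0^{-1}\in H(L)_{x,0+}$. The product in the statement is a group by Lemma \ref{banach}(4), so it contains $H(L)_x$.
\end{proof}

\subsection{A Lang theorem on the curve}\label{lang}

Let $b\in G(\Fb)$. Let $M\subset G_{\Fb}$ be the centralizer of its Newton cocharacter. Then $\Ad(b)\sigma$ is the Frobenius of an $F$-form of $M$, namely the $\sigma$-centralizer $J$. Let $P=MN$ be the parabolic subgroup such that $\Ad(b)\sigma$ has negative slopes on $\operatorname{Lie}N$. Thus $P=G$ if $b$ is basic.

Fix $x\in\BT(J)$, a Frobenius-stable $T$ whose apartment contains $x$, and $r>0$. Put
$$\tilde P=N\rtimes\tilde M,\qquad\KK(B)=N(B)\rtimes\tilde M(B)_{x,r}\subset\tilde P(B).$$
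The map $\iota:\tilde P\to P$ is a central extension, so $P$ acts on $\tilde P$ by conjugation. The maps $\varphi$ and $\Ad(b)\sigma$ together give isomorphisms $\varphi_b:\KK(B_I)\to\KK(B_{I/q})$.

\begin{defi}
A \emph{cut} is a non-empty finite union $\Sigma$ of $q^\Z$-orbits in $\mathbb R_{>0}$, with $1\notin\Sigma$. Its \emph{intervals} are the closed intervals between consecutive elements. Put
$$\CC^0=\Bigl(\prod_{I}\KK(B_I)\Bigr)^{\varphi_b=1},\qquad\CC^1=\Bigl(\prod_{\rho\in\Sigma}\KK(B_\rho)\Bigr)^{\varphi_b=1}.$$
An element $k\in\CC^0$ has boundary values $k^-,k^+\in\CC^1$, taken from the intervals to the left and to the right of each $\rho$. The group $\CC^0$ acts on $\CC^1$ by $k\cdot h=k^-h(k^+)^{-1}$. We put $\partial k=k\cdot1$.
\end{defi}

Both groups are finite products over sets of orbit representatives. We regard $\KK(B_\rho)$ as the factor of $\CC^1$ supported on the orbit of $\rho$. Put
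$$K=(H_{x,r}\rtimes T_r)^{\sigma_J},\qquad\mathcal N(S)=N(\O(Y_S))^{\varphi_b=1},\qquad\mathcal K=\mathcal N\rtimes\underline K .$$
The group $K$ is pro-$p$ and maps to $J_{x,r}$.

\begin{prop}\label{Lang}
The map $\partial:\CC^0\to\CC^1$ is a $\mathcal K$-torsor of v-sheaves. The same holds with $\KK(B)$ and $\mathcal K$ replaced by $H(B)_{x,r}$ and $(H_{x,r})^{\sigma_J}$.
\end{prop}

\begin{proof}
If $\partial k=1$, the components of $k$ glue to a $\varphi_b$-invariant point over $\O(Y_S)$. Since $\O(Y_S)^{\varphi=1}=\underline F(S)$, the stabilizer of $1$ is $\mathcal K$. It remains to show that $\CC^0(S)$ acts transitively on $\CC^1(S)$ when $S$ is strictly totally disconnected.

\emph{The additive case.} Let $a\in\mathbb R$ and $f\in B_\rho$ with $v(f)\ge a$. We claim that $f=\varphi(y)-y$ for some $y\in B_{[\rho,q\rho]}$ with $v(y)\ge a$. By iteration it is enough to solve this modulo $\{v_\rho\ge a+1\}$. We may then suppose that $f=[c]\pi^j$. We take $y=[d]\pi^j$ with $d^q-d=c$.

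If $j<a$, then $v(c)>0$. We choose $d=-\sum_{i\ge0}c^{q^i}$, so that $v(d)\geq v(c)$. If $j\ge a$, we choose any root $d\in R$; it satisfies $q\,v(d)\ge\min(0,v(c))$. In both cases $v_\rho(y)$ and $v_{q\rho}(y)$ are at least $a$. The element $[d^q]-[d]-[c]$ is divisible by $\pi$, and its Teichm\"uller coefficients have valuation at least $\min(v(d),q\,v(d))$. So $v_\rho(\varphi(y)-y-f)\ge a+1$. This proves the claim.

Summing over the orbits in $\Sigma$, we see that $\partial$ is surjective for the additive functor $B\mapsto B_{\ge a}$.

\emph{The factor $\TT_r$.} The model $\TT_r$ descends to $\O_F$, and its special fibre is a successive extension of copies of $\mathbb G_a$ over $\mathbb F_q$. Together with the congruence subgroups, this gives a complete Frobenius-stable filtration of $\TT_r(B^\circ)$. Its graded pieces are sums of copies of $B^\circ/\pi$. By the additive case and successive approximation, every element of $\CC^1$ can be moved to one with trivial component in $\TT_r$.

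\emph{The factor $H$.} We argue in the same way with the filtration $H(B)_{x,jr}$, $j\ge1$. By Lemma \ref{banach}(1) and (5), its graded pieces are sums of functors $B_{\ge a}/B_{\ge a+r}$, compatibly with Frobenius. This also proves the second assertion of the proposition.

\emph{The factor $N$.} The slope filtration reduces us to an isocrystal with negative slopes. Let $\phi$ be its Frobenius, extended by $\varphi$. Let $f$ be a vector whose coordinates are finite sums $\sum[c_j]\pi^j$ with $v_\rho\ge a$, where $a\in\Z$. Write $f=f_-+f_+$, separating the terms with $j<a$ from those with $j\ge a$. On $[\rho,q\rho]$ the coordinates satisfy $v(\varphi^if_-)\ge a+q^i-1$ for $i\ge0$, and $v(\varphi^{-i}f_+)\ge a$ for $i\ge1$. Hence
$$y=-\sum_{i\ge0}\phi^if_-+\sum_{i\ge1}\phi^{-i}f_+$$
converges, $v(y)-a$ is bounded below independently of $f$, and $\phi y-y=f$. By density and completeness, $\phi-1$ is surjective.
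\end{proof}

\subsection{The local system of a character}

Let $\chi$ be a character of $J_{x,r}/J_{x,r+}$. Push out the torsor $\partial$ along $\mathcal K\to K\to J_{x,r}\to\mu_p$. This gives a $\CC^0$-equivariant local system on $\CC^1$, which we again call $\L_\chi$. For $h\in\KK(B_\rho(R))$, the local system $h^*\L_\chi$ on $S$ does not depend on the cut containing $\rho$. It depends only on the image of $h$ in $\tilde M$.

\begin{lemm}\label{locsys}
\begin{enumerate}
\item If $h\in(\HH_{x,r}\rtimes\TT_r)(W(R^\circ))$, then $h^*\L_\chi$ is the pull-back of the Lang local system on $\V$ by the image of $h$ in $\V(R^\circ)$.
\item If $h\in\tilde M(B_\rho)_{x,r}$ and $\gamma\in\bar H(B_\rho)_{x,0+}$, then $(\Ad(\gamma)h)^*\L_\chi\simeq h^*\L_\chi$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By Lang's theorem, $h=\varphi_b(l)l^{-1}$ for a Witt vector point $l$ of $\HH_{x,r}\rtimes\TT_r$ over a pro-finite \'etale cover. By Lemma \ref{banach}(3), there is an element $k\in\CC^0$ equal to $l$ on $[\rho,q\rho]$, and $\partial k=h$. So the Lang torsor maps equivariantly to $\partial^{-1}(h)$.

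(2) We may ignore $N$. By Lemma \ref{banach}(2), $\Ad(\gamma)h=ch$ with $c\in H(B_\rho)_{x,r'}$ for some $r'>r$. Locally write $h=\partial k$. By Proposition \ref{Lang}, locally $(k^-)^{-1}ck^-=\partial k'$, where $k'$ has components in $H(B_I)_{x,r'}$. Then $\partial(kk')=ch$. The element $k'$ is unique up to $(H_{x,r'})^{\sigma_J}$, on which $\chi$ is trivial. Modulo this subgroup, $k\mapsto kk'$ is a well-defined $K$-equivariant map. It gives the required isomorphism.
\end{proof}

\section{The vanishing theorem}

\subsection{Hypotheses and notation}\label{hyp}

The space at infinite level $\M_\infty$ classifies isomorphisms $\mathcal E_1\dashrightarrow\mathcal E_b$ of $G$-bundles on the curve, defined away from $\xi=0$, and meromorphic and bounded by $\mu$ there \cite[Lecture 23]{SW}. To treat its two sides together, let $(b_1,b_2)$ be either $(1,b)$ or $(b,1)$. In the second case we invert the isomorphism. A point of $\M_\infty$ is then a meromorphic $G$-valued function $g$ on $Y_S$ with $g=b_2\varphi(g)b_1^{-1}$.

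For $i=1,2$, choose $x_i\in\BT(J_i)$ and $r_i>0$. We index by $i$ the objects that \S\ref{lang} attaches to $(b_i,x_i,r_i)$. \emph{We assume that $r_1>r_2$, and we fix a non-degenerate character $\chi$ of $(J_1)_{x_1,r_1}$.}

The two tori are centralizers of maximal split tori of $G_{\Fb}$, so they are conjugate. After changing $b$ in its $\sigma$-conjugacy class, we may suppose that they are equal, say to $T$. We lift $x_1$ and $x_2$ to the apartment of $T$ in $G_{\Fb}$. Note that at least one of $P_1$, $P_2$ is $G$.

The group $\mathcal K_i$ acts on $\mathcal E_{b_i}$ through $\iota$. Consider the v-stack
$$Z=[\M_\infty/(\mathcal K_1\times\mathcal K_2)].$$
The character $\chi$ defines a local system $\L_\chi$ on it.

\subsection{Cutting the curve}

Let $\Sigma$ be a cut. Let $\M^\Sigma$ be the sheaf of families $g=(g_I)$, indexed by the intervals of $\Sigma$, such that:
\begin{itemize}
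\item $g_I\in G(B_I)$ if $I$ contains no power of $q$;
\item $g_I\in G(B_I[1/\xi])$ if $1\in I$, with the same bound at $\xi=0$ as for $\M_\infty$;
\item $g_{I/q}=b_2\varphi(g_I)b_1^{-1}$.
\end{itemize}
Then $\M_\infty=\{g\in\M^\Sigma:g^-=g^+\}$. The group $\CC_1^0\times\CC^0_2$ acts on $\M^\Sigma$ by $g\mapsto\iota(k_2)g\,\iota(k_1)^{-1}$. We obtain a morphism
$$f_\Sigma:Z\longrightarrow Z^\Sigma=[\M^\Sigma/(\CC^0_1\times\CC^0_2)].$$
If $\Sigma\subset\Sigma'$, then $f_{\Sigma'}$ factors through $f_\Sigma$. The map from $Z$ to the local Hecke stack $[L^+G\backslash LG/L^+G]$, given by completion at $\xi=0$, also factors through $f_\Sigma$.

\begin{lemm}\label{fibre}
The fibre of $f_\Sigma$ over the image of $g\in\M_\infty(S)$ is the group over $S$
$$\mathcal R_g=\{(h_1,h_2)\in\CC_1^1\times\CC_2^1:\ g\,\iota(h_1)\,g^{-1}=\iota(h_2)\}.$$
The restriction of $\L_\chi$ to this fibre is $h_1^*\L_\chi$.
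\end{lemm}

\begin{proof}
Let $\tilde Z\subset\M^\Sigma\times\CC^1_1\times\CC^1_2$ be defined by $g^-\iota(h_1)=\iota(h_2)g^+$. It is stable under $\CC_1^0\times\CC^0_2$, and its fibre over $(h_1,h_2)=(1,1)$ is $\M_\infty$. By Proposition \ref{Lang}, $[\tilde Z/(\CC_1^0\times\CC_2^0)]=Z$. In this presentation $f_\Sigma$ forgets $h_1$ and $h_2$.
\end{proof}

\subsection{Artin--Schreier discs in the fibres}

Let $\disc$ be the functor $\Spa(R,R^+)\mapsto R^\circ$. It is the canonical compactification of the closed unit disc, and is proper over $\Spa C^\flat$. The space $\disc\times S$ is affinoid perfectoid, with ring $R_t$. Let $\AS$ be the local system on $\disc$ given by $y^p-y=t$ and a fixed isomorphism $\mathbb F_p\simeq\mu_p$.

\begin{defi}
An \emph{Artin--Schreier disc at $\rho$} for $g\in\M_\infty(S)$ is a pair of elements $e_i\in\KK_i(B_\rho(R_t))$, both equal to $1$ at $t=0$, such that $g\,\iota(e_1)g^{-1}=\iota(e_2)$ and $e_1^*\L_\chi\simeq\AS$ on $\disc\times S$. Here $\rho\notin q^\Z$.
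\end{defi}

\begin{prop}\label{discs}
Let $S$ be strictly totally disconnected, $g\in\M_\infty(S)$ and $s\in\pi_0(S)$. After shrinking $S$ around $s$, there is an Artin--Schreier disc for $g$ at some $\rho$.
\end{prop}

\begin{proof}
\emph{Step 1: a decomposition at $s$.} On a fixed annulus avoiding the poles, the coordinates of $g_s$ are limits of finite Teichm\"uller sums. These involve countably many elements of $C_s$. So on this annulus $g_s$ is defined over a complete algebraically closed subfield $C'\subset C_s$ with countable value group. Choose a radius $\rho$ of the annulus for which Lemma \ref{generic}(2) holds for both $(H_1,x_1)$ and $(H_2,x_2)$. Put $L=B_\rho(C')$. We claim that
\begin{equation}\label{dec}
g_s=u_2k_2\,n\,k_1^{-1}u_1^{-1},\qquad u_i\in N_i(L),\quad k_i\in H_i(L)_{x_i},\quad n\in N_G(T)(L),
\end{equation}
where the maps $H_i\to G$ are understood.

We use the Iwasawa and Bruhat decompositions for a valued root datum, which do not require a discrete valuation \cite[7.3.1 and 7.3.4]{BT1}. By symmetry suppose that $P_1=G$. The first decomposition gives $g_s\in N_2(L)\,u\,n'H_1(L)_{x_1}$, with $u\in H_2(L)$ unipotent and $n'\in N_G(T)(L)$. The second, applied in $H_2$, gives $u\in H_2(L)_{x_2}\,n''\,H_2(L)_{n'x_1}$, with $n''$ normalizing $T$. In $G(L)$ we have $n'^{-1}H_2(L)_{n'x_1}n'\subset H_1(L)_{x_1}$. This proves \eqref{dec}.

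Let $w$ be the image of $n$ in the relative Weyl group, and $\dot w\in N_G(T)(\Fb)$ a representative. Choose a positive system $\Phi^+$ for $M_1$ such that every $a\in\Phi^+$ satisfies one of the conditions
\begin{equation}\label{pos}
wa\text{ is a root of }N_2,\qquad\text{or}\qquad wa\text{ is a root of }M_2\text{ and }(wa)(x_2-nx_1)\ge0.
\end{equation}
This is possible because the roots of $G$ satisfying \eqref{pos} contain a positive system.

Let $Q=U^+T$ be the corresponding Borel subgroup of $M_1$. We regard it as a subgroup of $\tilde M_1=H_1\rtimes T$, with $U^+\subset H_1$. Similarly $\dot wQ\dot w^{-1}\subset P_2$ is regarded as a subgroup of $\tilde P_2$. Put $\mathcal Q=\bigl(\prod_{a\in\Phi^+}\mathcal U_{a,x_1,r_1}\bigr)\rtimes\TT_{r_1}$. Its $\Ob$-points are $Q(\Fb)\cap(M_1)_{x_1,r_1}$, and their image in $\V$ is $\V^+$. Write $\HH$ and $\mathsf H$ for the parahoric model of $H_1$ at $x_1$ and its reductive quotient.

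\emph{Step 2: an integral leading term.} By Lemma \ref{generic}(2), $k_1$ is the product of an element of $H_1(L)_{x_1,0+}$ and an element of $\HH(W(\O_{C'}))$. Let $\bar k\in\mathsf H(\kappa)$ be the reduction of the latter, where $\kappa$ is the residue field of $C_s$.

Apply the valuative criterion to the flag variety of $\mathsf H$ and the valuation ring $\varinjlim R_U^\circ/R_U^{\circ\circ}$. We get $\bar k=\bar k_0\bar\beta$, where $\bar k_0$ is defined over this valuation ring and $\bar\beta$ lies in the Borel subgroup given by $\Phi^+$. By smoothness, after shrinking, $\bar k_0$ lifts to $k_0\in\HH(W(R^\circ))$. Likewise $\bar\beta$ lifts to a $W(\O_{C_s})$-point $\beta$ of the smooth subgroup of $\HH$ with generic fibre $U^+T_{H_1}$. This subgroup normalizes $\mathcal Q$. By Lemma \ref{generic}(1),
\begin{equation}\label{dec2}
k_1=k_+\,k_{0,s}\,\beta,\qquad k_+\in H_1(B_\rho(C_s))_{x_1,0+}.
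\end{equation}

\emph{Step 3: a disc in the Borel subgroup.} On the perfect vector group $\V$, the multiplicative local system $\L_\chi$ is the Artin--Schreier sheaf of an additive function $\psi$. The group $\mathsf H$ acts on $\V$ by (F3). Choose additive coordinates $t_1,\dots,t_d$ on $\V^+$, and write
$$\psi\bigl(\Ad(k)(t_1,\dots,t_d)\bigr)=\sum_{i,j}c_{ij}(k)\,t_i^{p^j}.$$
This function has the same Artin--Schreier sheaf as $\sum_ic_i(k)t_i$, where $c_i=\sum_jc_{ij}^{p^{-j}}$. By Lemma \ref{nondeg}, the functions $c_i$ have no common zero on the perfection of $\mathsf H$. So they generate the unit ideal. After shrinking, some $c_i(k_0)$ is therefore a unit of $R^\circ$.

The map from the Witt vector points of $\mathcal Q$ onto $\V^+$ has connected pro-unipotent kernel. It thus has a section over the $i$-th axis, which we may take to send $0$ to $1$. Evaluate this section at $c_i(k_0)^{-1}t$. We obtain $e_0\in\mathcal Q(W(R_t^\circ))$, equal to $1$ at $t=0$. By Lemma \ref{locsys}(1),
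\begin{equation}\label{AS}
(\Ad(k_0)e_0)^*\L_\chi\simeq\AS.
\end{equation}

\emph{Step 4: spreading out.} Put $\gamma_{1,s}=u_1k_+k_{0,s}$ and $\gamma_{2,s}=u_2k_2\,n\beta^{-1}\dot w^{-1}$. These are points of $P_1$ and $P_2$ over $B_\rho(C_s)$. By \eqref{dec} and \eqref{dec2}, they satisfy $g_s\gamma_{1,s}=\gamma_{2,s}\dot w$. After shrinking, they lift to $\gamma_i\in P_i(B_\rho(R))$ with
$$g\gamma_1=\gamma_2\dot w.$$
Indeed, one of the two parabolics is $G$. We lift the point of the other by Lemma \ref{spread}(2), and define the remaining point by the equation. Put
$$e_1=\Ad(\gamma_1)e_0\in\tilde P_1(B_\rho(R_t)),\qquad e_2=\Ad(\gamma_2)(\dot we_0\dot w^{-1})\in\tilde P_2(B_\rho(R_t)).$$
Then $g\,\iota(e_1)g^{-1}=\iota(e_2)$, and both elements are $1$ at $t=0$.

The image of $\gamma_1k_0^{-1}$ in $\bar H_1$ specializes to that of $k_+$. After shrinking it lies in $\bar H_1(B_\rho(R))_{x_1,0+}$, by Lemma \ref{spread}(1). So $e_1\in\KK_1(B_\rho(R_t))$ by Lemma \ref{banach}(4). By \eqref{AS} and Lemma \ref{locsys}(2), $e_1^*\L_\chi\simeq\AS$.

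It remains to see that $e_2\in\KK_2(B_\rho(R_t))$. The projection $\tilde P_2\to T$ is a homomorphism to a commutative group. So the $T$-component of $e_2$ is the transform by $w$ of that of $e_0$. By (F1) it is a $W(R_t^\circ)$-point of $\TT_{r_1}$, hence of $\TT_{r_2}$.

For the $H_2$-component we specialize to $B=B_\rho((C_s)_t)$, where
$$e_{2,s}=\Ad(u_2k_2)\bigl(n\,(\beta^{-1}e_{0,s}\beta)\,n^{-1}\bigr),\qquad\beta^{-1}e_{0,s}\beta\in\mathcal Q(B^\circ).$$
Write $n=\tau\dot w$ with $\tau\in T(L)$. The element $\dot w$ carries $\mathcal U_{a,x_1,r_1}$ to $\mathcal U_{wa,\dot wx_1,r_1}$, and $\tau$ rescales the coordinates. So $n$ carries $\mathcal U_{a,x_1,r_1}(B^\circ)$ into the part of $U_{wa}(B)$ where $v_{nx_1}\ge r_1$. By \eqref{pos}, this lies in $N_2(B)$ or in $H_2(B)_{x_2,r_1}$.

Finally $k_2$ normalizes $\tilde M_2(B)_{x_2,r_1}$, by Lemmas \ref{generic}(2) and \ref{banach}(4). Hence the $H_2$-component of $e_{2,s}$ lies in $H_2(B)_{x_2,r_1}$. Since $r_1>r_2$, Lemma \ref{spread}(1) shows that, after shrinking, the $H_2$-component of $e_2$ lies in $H_2(B_\rho(R_t))_{x_2,r_2}$.
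\end{proof}

\subsection{Vanishing of cohomology}

Let $\O=\Z_\ell[\mu_p]\subset\overline{\mathbb Q}_\ell$. We work with complexes of $\O$-modules on v-sites, where direct image commutes with every base change. Bounded \'etale torsion complexes embed fully faithfully in this setting \cite[\S14]{Sch}.

Call a complex a \emph{coefficient complex} if it is a bounded \'etale complex of $\O/\ell^m$-modules, or if it has the form $(R\varprojlim_m\F_m)[1/\ell]$ for a uniformly bounded system of such complexes. For a coefficient complex $\F$ on an affinoid perfectoid $S$,
\begin{equation}\label{acyc}
R\Gamma(\disc\times S,\F)=R\Gamma(S,\F),\qquad R\Gamma(\disc\times S,\AS\otimes\F)=0.
\end{equation}
In the torsion case the first formula is the acyclicity of the disc, with proper base change and the projection formula \cite[\S\S19, 22]{Sch}. The second follows because the covering $y^p-y=t$ is again $\disc$. Both formulas pass to the limit over $m$. They survive inverting $\ell$ because the spaces are quasicompact and quasiseparated.

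\begin{theo}\label{vanish}
Let $\F'$ be the pull-back to $Z$ of a coefficient complex on the local Hecke stack. Let $\F$ be a sheaf of $\O$-modules on $Z$ which is pulled back from $Z^\Sigma$ for every cut $\Sigma$. Then
$$R\operatorname{Hom}_Z(\F,\L_\chi\otimes\F')=0.$$
The same holds with $\O/\ell^m$ in place of $\O$.
\end{theo}

\begin{proof}
Fix $\Sigma$, and suppose that $g\in\M_\infty(S)$ has an Artin--Schreier disc $e=(e_1,e_2)$ at some $\rho\in\Sigma$. We first show that
\begin{equation}\label{fib0}
R\Gamma(\mathcal R_g,\L_\chi\otimes\F')=0.
\end{equation}
On $\mathcal R_g$ the complex $\F'$ is pulled back from $S$. Consider the $S$-morphism
$$\alpha:\disc\times\mathcal R_g\to\mathcal R_g,\qquad(t,h)\mapsto e(t)h.$$
It is the identity at $t=0$. So the complex in \eqref{fib0} is a retract of $R\Gamma(\disc\times\mathcal R_g,\alpha^*\L_\chi\otimes\F')$.

Locally on $\mathcal R_g$ we have $h_1=\partial k$, and then
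$$e_1h_1=k\cdot\bigl((k^-)^{-1}e_1k^-\bigr).$$
By the equivariance of $\L_\chi$ and Lemma \ref{locsys}(2), $\alpha^*\L_\chi$ is isomorphic to $\AS$ locally on $\mathcal R_g$. By \eqref{acyc}, the direct image of $\alpha^*\L_\chi\otimes\F'$ under the projection to $\mathcal R_g$ is zero. This proves \eqref{fib0}. The same argument applies after any base change $S'\to S$.

Let $U^\Sigma\subset Z^\Sigma$ be the v-image of all $S\to\M_\infty$ that have an Artin--Schreier disc at an element of $\Sigma$. Put $U_\Sigma=f_\Sigma^{-1}(U^\Sigma)$. By Lemma \ref{fibre} and \eqref{fib0}, $Rf_{\Sigma*}(\L_\chi\otimes\F')$ vanishes on $U^\Sigma$. By adjunction,
$$R\operatorname{Hom}_{U_\Sigma}(\F,\L_\chi\otimes\F')=0.$$
The substacks $U_\Sigma$ increase with $\Sigma$. By Proposition \ref{discs} and the compactness of $\pi_0(S)$, every strictly totally disconnected $S\to\M_\infty$ maps into one of them. So $Z$ is their filtered union. The theorem follows by taking the derived limit over $\Sigma$.
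\end{proof}

\section{Main results}

\subsection{Cohomology of the tower}

The space $\M_K=\M_\infty/K$ is separated and \'etale over a Schubert variety in the $B^+_{\mathrm{dR}}$-affine Grassmannian. Let $\mathcal S$ be an object of the Satake category over $\Z_\ell$ supported on this Schubert variety. Its reductions modulo $\ell^m$ are universally locally acyclic, and both they and their Verdier duals come from the local Hecke stack \cite[Chapter VI]{FS}. As in \cite[\S IX.3]{FS}, put
$$R\Gamma_c(\M_K,\mathcal S_\Lambda)=\Bigl(\varinjlim_U\,R\varprojlim_m R\Gamma_c(U,\mathcal S/\ell^m)\Bigr)\otimes^L_{\Z_\ell}\Lambda,$$
where $U$ runs over the quasicompact open subsets of $\M_K$. The colimit $\mathbf H^i$ of the cohomology groups over $K$ is a smooth representation of $G(F)\times J(F)$. For $K$ pro-$p$, one has $(\mathbf H^i)^K=H^i_c(\M_K,\mathcal S_\Lambda)$.

\begin{prop}\label{disjoint}
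Keep the hypotheses of \S\ref{hyp}, and let $\Lambda$ be an $\O$-algebra. Then the character $\chi\boxtimes1$ of $(J_1)_{x_1,r_1}\times(J_2)_{x_2,r_2}$ does not occur in $\mathbf H^i$.
\end{prop}

\begin{proof}
Let $\Gamma=K_1\times K_2$, a pro-$p$ group. Choose an open subgroup $K\subset G(F)$ that is normalized by $\Gamma$ and lies deep enough in the Moy--Prasad group on the side of $G$. Let $A$ be the $(\Gamma,\chi\boxtimes1)$-isotypic summand of $R\Gamma_c(\M_K,\mathcal S_\O)$. Its formation commutes with change of coefficients. So it suffices to show that $A\otimes^L_\O E=0$ when $E$ is the residue field or the fraction field of $\O$.

The $\Gamma$-stable $U$ are cofinal. For each of them, local acyclicity shows that $R\Gamma_c(U,\mathcal S/\ell^m)$ is perfect, and its dual is $R\Gamma(U,\mathbb D\mathcal S/\ell^m)$. Pass to the limit over $m$, tensor with $E$, take isotypic parts, and pass to the limit over $U$. We find that the $E$-linear dual of $A\otimes^LE$ is
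\begin{equation}\label{dualA}
R\Gamma\bigl([\M_\infty/\Gamma],\L_\chi\otimes\F'\bigr),
\end{equation}
where $\F'$ is the coefficient complex $\mathbb D\mathcal S\otimes E$. (Exchanging $\chi$ and $\chi^{-1}$ is harmless, since both are non-degenerate.)

If $b$ is basic, then $[\M_\infty/\Gamma]=Z$. In general $[\M_\infty/\Gamma]\to Z$ is a v-locally trivial fibration with fibre $\mathcal N_1\times\mathcal N_2$. This is a successive extension of Banach--Colmez spaces of positive slope \cite[III.5.1]{FS}. For slope $\lambda\le1$ such a space is a perfectoid open polydisc \cite[II.2.5]{FS}. For $\lambda>1$, evaluation at $\xi=0$ makes it an extension of an affine space by a space of slope $\lambda-1$. Open polydiscs and affine spaces are increasing unions of closed polydiscs. As in \eqref{acyc}, the fibration therefore does not change the cohomology of a coefficient complex.

So \eqref{dualA} equals $R\Gamma(Z,\L_\chi\otimes\F')$, which is zero by Theorem \ref{vanish}.
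\end{proof}

\subsection{Equality of the two filtrations}

\begin{theo}\label{main}
Let $G$ be a connected reductive group over a non-archimedean local field $F$, and let $b$ and $\mu$ be arbitrary. Let $\Lambda$ be a $\Z_\ell$-algebra, with $\ell\ne p$. Then for all $i$ and all $r\ge0$,
$$\sum_{x\in\BT(G)}(\mathbf H^i)^{G_{x,r+}}=\sum_{y\in\BT(J)}(\mathbf H^i)^{J_{y,r+}}.$$
\end{theo}

\begin{proof}
After a faithfully flat extension of scalars, $\Lambda$ is an $\O$-algebra. Let $(J_1,J_2)$ be $(G,J)$ or $(J,G)$, and let $x_2\in\BT(J_2)$. Consider the representation $V=(\mathbf H^i)^{(J_2)_{x_2,r+}}$ of $J_1(F)$. We have to show that $V=V_{\le r}$.

Suppose not. By Lemma \ref{exist}, $V/V_{\le r}$ contains a non-degenerate character $\chi$ of some depth $r_1>r$. Isotypic parts are exact, so $\chi$ also occurs in $V$. Choose $r_2\in(r,r_1)$ with $(J_2)_{x_2,r_2}=(J_2)_{x_2,r+}$. This contradicts Proposition \ref{disjoint}.
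\end{proof}

\begin{coro}
Let $\Lambda$ be $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. If $\Pi$ and $\Pi'$ are irreducible representations of $G(F)$ and $J(F)$, and $\Pi\boxtimes\Pi'$ is a subquotient of $\mathbf H^i$, then $\Pi$ and $\Pi'$ have the same depth.
\end{coro}

\begin{proof}
Otherwise, apply Lemma \ref{exist} to the deeper of the two. By exactness of isotypic parts, this contradicts Proposition \ref{disjoint}.
\end{proof}

Suppose that $b$ is basic. The spaces $\check\M_{K'}=\M_\infty/K'$, for $K'\subset J(F)$, form the dual tower \cite[Corollary 23.3.2]{SW}. The comparison theorem identifies $\mathbf H^i$ with $\varinjlim_{K'}H_c^i(\check\M_{K'},\mathcal S_\Lambda)$. Since all the levels in Theorem \ref{main} are pro-$p$, that theorem now reads as follows.

\begin{coro}\label{dual}
For $b$ basic and every $r\ge0$, the comparison isomorphism restricts to an isomorphism
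$$\sum_{x\in\BT(G)}H^i_c(\M_{G_{x,r+}},\mathcal S_\Lambda)\xrightarrow{\ \sim\ }\sum_{y\in\BT(J)}H^i_c(\check\M_{J_{y,r+}},\mathcal S_\Lambda).$$
\end{coro}

\begin{rema}
The theorem also gives a statement about complexes. Let $\Lambda$ be an $\O$-algebra. Consider the compact inductions of the trivial characters of the $G_{x,r+}$, and those of the non-degenerate characters of depth greater than $r$. They are projective, and together they generate the category of smooth representations, by Lemma \ref{exist}. There is no non-zero map between the two families, by Proposition \ref{disjoint} for $b=1$ and $\mu=0$. So $V\mapsto V_{\le r}$ is the projection onto a direct factor of the category. This is the usual decomposition by depth (compare \cite[II.5]{Vig}). The equivariant cohomology complex of the tower thus splits into four summands, according to the depths for $G(F)$ and $J(F)$. Theorem \ref{main} says that the two mixed summands are zero.
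\end{rema}

\section{Application to the Lubin--Tate and Drinfeld towers}

Let $F/\mathbb Q_p$ be finite, $G=\GL_n$ and $J=D^\times$, where $D$ is the division algebra of invariant $1/n$. Let $\Lambda=\Z/\ell^m\Z$. The building of $J$ is a point, and $D^\times_{r+}=1+\mathfrak p_D^{\lfloor nr\rfloor+1}$.

Put $X=\mathbb P^{n-1}_C$. In the language of diamonds, smooth $D^\times$-equivariant sheaves on $X$ are \'etale sheaves on $[X/D^\times]$. The correspondence $\mathrm{JL}$ of \cite{Far} is induced by the isomorphism $[X/D^\times]\simeq[\Omega_C/\GL_n(F)]$. For such a sheaf $\F$ of $\Lambda$-modules, the comparison isomorphism is
$$\mathbf H^i(\F):=\varinjlim_KH^i_c(\M^{\mathrm{LT}}_K,\F)\simeq\varinjlim_{K'}H^i_c(\M^{\mathrm{Dr}}_{K'},\mathrm{JL}(\F)),$$
both sides being $H^i_c(\M_\infty,\F)$.

\subsection{The depth of an equivariant sheaf}

For rational $r>0$, let $\mathbf D_r$ be the affinoid group over $C$ of elements $1+\delta$ with $v(\delta)\ge r$. Here $v$ is the tensor norm on $D\otimes_FC$ induced by the valuation of $D$. The group $\mathbf D_r$ contains $D_r^\times$ and acts on $X$.

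\begin{defi}
The \emph{depth} $d(\F)\in[0,\infty]$ is the infimum of those $r$ for which the restriction of $\F$ to $[X/D^\times_r]$ is pulled back from $[X/\mathbf D_r]$.
\end{defi}

The constant sheaf has depth $0$. The next lemma is a variant of the Krasner-type rigidity used in \cite{Far} to define smooth actions.

\begin{lemm}
If the underlying sheaf of $\F$ on $X$ is constructible, then $d(\F)<\infty$.
\end{lemm}

\begin{proof}
As $r\to\infty$, the spatial diamonds $\mathbf D_r\times X$, $\mathbf D_r^2\times X$ and $D_r^\times\times X$ all have limit $X$. Constructible sheaves and their morphisms on such a limit are the colimit of those at the finite stages \cite[\S20]{Sch}. So for large $r$, the identity of $\F$ extends to an isomorphism between the two pull-backs of $\F$ to $\mathbf D_r\times X$. For larger $r$, this isomorphism satisfies the cocycle condition and agrees with the given action of $D_r^\times$.
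\end{proof}

\subsection{Comparison of the two towers in finite depth}

\begin{theo}\label{LT}
Let $\F$ be a smooth $D^\times$-equivariant sheaf of $\Lambda$-modules on $\mathbb P^{n-1}_C$. For every real $r\ge d(\F)$ and every $i$, the comparison isomorphism restricts to
$$\sum_{x\in\BT(\GL_n)}H^i_c\bigl(\M^{\mathrm{LT}}_{G_{x,r+}},\F\bigr)\xrightarrow{\ \sim\ }H^i_c\bigl(\M^{\mathrm{Dr}}_{1+\mathfrak p_D^{\lfloor nr\rfloor+1}},\mathrm{JL}(\F)\bigr).$$
In particular, for integers $j\ge d(\F)+1$, the group $1+\mathfrak p_D^{n(j-1)+1}$ acts trivially on the compactly supported cohomology of $\F$ on the Lubin--Tate space of level $1+\pi^jM_n(\O_F)$.
\end{theo}

\begin{proof}
Extend scalars to the self-injective ring $\O/\ell^m$. By the proof of Theorem \ref{main}, it suffices to prove Proposition \ref{disjoint} for $\mathbf H^i(\F)$ when $r_1>r_2>d(\F)$. Choose a rational $r_0$ with $d(\F)<r_0<r_2$.

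Let $\Sigma$ be a cut and $I$ its interval containing $1$. The Gross--Hopkins map sends a modification $g:\mathcal E_1\dashrightarrow\mathcal E_b$ to the class of $g_I$ in the minuscule Schubert cell $X\subset LG/L^+G$. So it is defined on all of $\M^\Sigma$. It is invariant under the group $\CC^0$ on the side of $\GL_n$. The group $\CC^0$ on the side of $D^\times$ acts on its target through $B_I\to R^\sharp$.

On that side, the chart of \S\ref{charts} is the Gauss decomposition of matrices. The norm of $D\otimes\Fb$ is the matrix norm attached to the point of the building. Hence elements of $\KK(B_I)$ have images $1+\delta$ with $v(\delta)\ge r_2>r_0$. The map $B_I\to R^\sharp$ does not increase norms, so $\CC^0$ acts on $X$ through $\mathbf D_{r_0}$. Thus $Z\to[X/\mathbf D_{r_0}]$ factors through $Z^\Sigma$, and $\F$ is pulled back from $Z^\Sigma$.

Theorem \ref{vanish} now gives $R\operatorname{Hom}_Z(\F,\L_\chi\otimes\O/\ell^m)=0$. By Poincar\'e duality on the smooth spaces $\M_K^{\mathrm{LT}}$, the cohomology of this complex is, up to shift and twist, the dual of the $\chi\boxtimes1$-isotypic part of $\mathbf H^*(\F)$. So that part vanishes.

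For the last assertion take $r=j-1$, with $x$ the standard vertex.
\end{proof}

\begin{rema}
The threshold cannot be lowered in general. Suppose that $\Lambda$ contains the required roots of unity. Let $\F$ be the constant sheaf, with $D^\times$ acting through a character $\eta$ of depth $r_0>0$. Then $d(\F)\le r_0$, and $\mathbf H^i(\F)=\mathbf H^i(\Lambda)\otimes\eta$.

Let $0\le r<r_0$ and $i=2n-2$. The left side in Theorem \ref{LT} is non-zero. By the theorem for the constant sheaf, $D^\times_{r+}$ acts on it through $\eta$, which is non-trivial on that group. So the conclusion fails for every $r<r_0$, and $d(\F)=r_0$.
\end{rema}

\end{document}
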